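\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Eigenvalue universality for matrix series]{Eigenvalue Universality for Matrix Series:\\ Small Singular Values and Brown Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

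\begin{document}

\begin{abstract}
We prove that the mean and covariance of a random linear combination of
$n\times n$ matrices determine its asymptotic eigenvalue distribution
whenever the covariance lies between constant multiples of those of the
GOE and the complex Ginibre ensemble. The coefficients are independent
with uniformly integrable squares. They may be discrete, and no
independence of entries or rows is assumed in any basis. The eigenvalues
follow the Brown measure of the associated free model. The main estimate
bounds the $j$th smallest singular value from below by $jn^{-1-\delta}$
with high probability, and the exponent one is optimal. In particular,
random signs on an arbitrary orthonormal basis of real matrices give a
matrix that is invertible with high probability and obeys the circular law.
\end{abstract}

\maketitle

\section{Eigenvalues of matrix series}

When do the mean and covariance of a random matrix determine its
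eigenvalue distribution? We show that, if the matrix depends linearly on
independent variables, a two-sided bound on the covariance is enough.

Write $\norm\cdot$, $\norm\cdot_2$ and $\norm\cdot_1$ for the operator,
Hilbert--Schmidt and trace norms on $M_n(\C)$, and $s_1\ge\dots\ge s_n$
for the singular values. We regard $M_n(\C)$ as a real Hilbert space with
$\ip T{T'}=\operatorname{Re}\Tr T^*T'$. A \emph{matrix series} is a sum
\[
 X=\sum_{i=1}^N\sum_{l=1}^d\xi_{il}B_{il},
\]
where the $B_{il}\in M_n(\C)$ are deterministic and the $\xi_i\in\R^d$ are
independent and centered with identity covariance. We assume that
$\E|\xi_i|^2\one_{\{|\xi_i|>t\}}\le\omega(t)$ for a fixed function $\omega$
tending to zero at infinity. The integer $d$ is fixed and $N$ is
arbitrary. Complex coefficients correspond to $d=2$.

Let $Y$ be a GOE matrix with off-diagonal variance $1/n$. For even $n$ we
may instead take the quaternionic Ginibre matrix
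$Y=\bigl(\begin{smallmatrix}Y_1&Y_2\\-\bar Y_2&\bar Y_1\end{smallmatrix}\bigr)$,
where $Y_1,Y_2$ have independent circular Gaussian entries of variance
$1/n$. Our hypothesis on $X$ is
\begin{equation}\label{eq:cov}
 K^{-1}\E\ip TY^2\le\E\ip TX^2\le\frac Kn\norm T_2^2
 \qquad\text{for all }T\in M_n(\C).
\end{equation}
For the GOE, $\E\ip TY^2$ is $2/n$ times the squared Hilbert--Schmidt norm
of the real symmetric part of $T$. For example, \eqref{eq:cov} holds, with
$2K$ in place of $K$, for every real series whose $n^2\times n^2$
covariance matrix has spectrum in $[1/(Kn),K/n]$.

\begin{theorem}[Small singular values]\label{thm:small}
Assume \eqref{eq:cov}, and let $A$ be deterministic with
$s_{\lceil n/2\rceil}(A)\le K$. For $0<\delta\le1$, with probability at
least $1-Cn^{-c_0\delta}$,
\[
 s_{n+1-j}(A+X)\ge j\,n^{-1-\delta}\qquad(1\le j\le n).
\]
Here $c_0>0$ is absolute and $C$ depends only on $K,d,\omega,\delta$.
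\end{theorem}

Let $\mu_M$ be the empirical eigenvalue measure of $M$ and $d_{\rm BL}$ the
bounded Lipschitz distance. The free model of $A+X$ is
$\mathsf x=A\otimes1+\sum B_{il}\otimes\mathsf s_{il}$, where the
$\mathsf s_{il}$ are free standard semicircular elements of a tracial von
Neumann algebra $(\mathcal A,\tau)$. Put $\tau_n=n^{-1}\Tr\otimes\,\tau$.
The Brown measure $\nu_{\mathsf x}$ is the probability measure with
$\int\log|w-z|\,d\nu_{\mathsf x}(w)=\tau_n(\log|\mathsf x-z|)$ for all
$z\in\C$ \cite{Brown}. It depends only on $A$ and the covariance of $X$.

\begin{theorem}[Eigenvalue universality]\label{thm:brown}
Assume \eqref{eq:cov} and $\norm A_2^2\le Kn$. Then
\[
 \E\,d_{\rm BL}(\mu_{A+X},\nu_{\mathsf x})\le\epsilon_n,
\]
where the sequence $\epsilon_n\to0$ depends only on $K,d,\omega$. In
particular, $A+X$ has the same asymptotic eigenvalue distribution as the
Gaussian matrix with the same mean and covariance.
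\end{theorem}

\begin{corollary}[Arbitrary bases]\label{cor:basis}
Let the $\xi_i$ be independent copies of a fixed real variable with mean
zero and variance one. For any orthonormal bases $(B_i)$ of $M_n(\R)$, the
matrices $n^{-1/2}\sum_i\xi_iB_i$ are invertible with probability tending
to one and satisfy the circular law in probability. The invertibility
statement also holds for any orthonormal bases of the real symmetric or
the Hermitian matrices.
\end{corollary}

\begin{proof}
All three covariances satisfy \eqref{eq:cov}. The first is that of the
real Ginibre matrix, which obeys the circular law \cite{TV}.
\end{proof}

Our starting point is \cite[Theorem~5.2]{Zhao}. For random convolutions on
finite groups, introduced in this generality by Adamczak \cite{Adamczak},
Zhao finds the singular-value distribution for all coefficients of finite
variance, but the eigenvalue distribution only for Gaussian coefficients.
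The same gap exists for matrix series in general. The theories of
universality \cite{BvH} and intrinsic freeness \cite{BBvH} describe their
singular values, but do not give the lower bound on $s_n$ that is needed
for eigenvalues. Theorem~\ref{thm:small} supplies this bound.

For independent identically distributed entries, Theorem~\ref{thm:brown}
recovers the universality theorem of Tao and Vu \cite{TV} in probability.
Invertibility for discrete variables was known for independent entries
\cite{RV}, symmetric matrices \cite{CTV} and correlated pairs of entries
\cite{GNT,NO}. These proofs expose rows or columns. Our condition on $A$
is of the type used for independent entries in \cite{JSS}. Alt and
Kr\"uger \cite{AK} treat decaying correlations under a hypothesis on
$s_n$, which they verify when conditional densities exist. Han and Song
\cite{HS} treat very inhomogeneous variance profiles under a continuity
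assumption on the entries, a situation that \eqref{eq:cov} does not cover.
To our knowledge, Corollary~\ref{cor:basis} is new even for random signs
and exact invertibility.

The Ginibre ensemble shows that the exponent one in
Theorem~\ref{thm:small} is optimal. The probability bound is weaker than
those known for independent entries. Neither side of \eqref{eq:cov} can
simply be omitted: skew-symmetric matrices of odd size are singular, and
adding a random sign times $\Id$ to a Ginibre matrix makes the limiting
spectrum random.

The proof replaces row exposure by an integration by parts in the
coefficients, in the manner of \cite{KKP}, carried below the eigenvalue
spacing $1/n$. At that scale the change of one coefficient need not be a
small perturbation. Only about $n$ coefficients fail to be small at a
time, and we show that they can be discarded. Throughout, $C,c>0$ depend
only on $K,d,\omega,\delta$, and $n$ is large. We use the matrix Chernoff
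and Bernstein inequalities of \cite{Tropp}.

\section{Covariance and mesoscopic singular values}

The upper bound in \eqref{eq:cov} makes the coefficient matrices a Bessel
family, and the lower bound provides a dual family. After recording these
facts we count the singular values at scales above $n^{-1/2}$ by convexity.

\subsection{Dual families}

Write $\alpha=(i,l)$. Call $(D_\alpha)$ a \emph{Bessel family} if
$\sum_\alpha|\Tr TD_\alpha|^2\le Cn^{-1}\norm T_2^2$ for all $T$. By
duality, and by testing on rank-one matrices, such a family satisfies
\begin{equation}\label{eq:bessel}
 \Bigl\|\sum_\alpha c_\alpha D_\alpha\Bigr\|_2^2\le\frac Cn\sum_\alpha|c_\alpha|^2,
 \qquad
 \sum_\alpha\norm{TD_\alpha T'}_2^2\le\frac Cn\norm T_2^2\norm{T'}_2^2 .
\end{equation}
In particular $\norm{D_\alpha}_2^2\le C/n$ and
$\sum\norm{D_\alpha}_2^2\le Cn$, while $\sum D_\alpha D_\alpha^*$ and
$\sum D_\alpha^*D_\alpha$ have bounded norm. By \eqref{eq:cov},
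$(B_\alpha)$ is a Bessel family.

The matrix $Y$ is a multiple of the standard Gaussian vector of a real
subspace $\mathcal V\subset M_n(\C)$. Its covariance operator $\mathcal C$
has norm at most $2/n$. Put $\rho=1$ for the GOE and $\rho=0$ in the
quaternionic case. Direct computation gives
\begin{equation}\label{eq:Y}
 \Bigl\|\E YTY^*-\frac{\Tr T}n\Id\Bigr\|_2\le\frac{\norm T_2}n,\qquad
 \Bigl\|\E YTY-\rho\frac{\Tr T}n\Id\Bigr\|_2\le\frac{\norm T_2}n,
\end{equation}
and, for unit vectors $u,v$,
\begin{equation}\label{eq:flat}
 \frac1n\le\E|u^*Yv|^2\le\frac2n,\qquad\text{hence}\qquad
 \sum_\alpha|u^*B_\alpha v|^2\ge\frac1{Kn}.
\end{equation}
Every subspace $E\subset\C^n$ lies in one of dimension at most $2\dim E$
whose orthogonal projection belongs to $\mathcal V$. Indeed, add to $E$ its
image under complex conjugation, or under $(x,x')\mapsto(\bar x',-\bar x)$
in the quaternionic case. If $\Pi\in\mathcal V$ is an orthogonal
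projection, then $T\mapsto\Pi T\Pi$ is an orthogonal projection of
$\mathcal V$.

\begin{lemma}[Dual family]\label{lem:dual}
There is a Bessel family $(D_\alpha)$ such that
$\sum_\alpha\Phi(D_\alpha,B_\alpha)=\E\,\Phi(Y,Y)$ for every real-bilinear
map $\Phi$.
\end{lemma}

\begin{proof}
Let $\mathcal BT=(\ip T{B_\alpha})_\alpha$. Since
$\norm{\mathcal C^{1/2}T}_2\le\sqrt K|\mathcal BT|$, there is a real-linear
map $\Psi$ of norm at most $\sqrt K$ with $\Psi\mathcal B=\mathcal C^{1/2}$.
Let the $D_\alpha$ be the images of the coordinate vectors under
$\mathcal C^{1/2}\Psi$. This map has norm at most $\sqrt{2K/n}$, so the
family is Bessel. Moreover
$\sum D_\alpha\ip T{B_\alpha}=\mathcal CT=\E\,Y\ip TY$ for all $T$, which
is equivalent to the asserted identity.
\end{proof}

\subsection{Counting by convexity}

For $M=\sum_js_ju_jv_j^*$ and $y>0$ put
\[
 \hat M=\begin{pmatrix}0&M\\M^*&0\end{pmatrix},\quad
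 G(y)=(\hat M-\ii y)^{-1},\quad
 m(y)=\frac1n\sum_j\frac y{s_j^2+y^2},\quad r(y)=\#\{j:s_j\le y\}.
\]
The $n\times n$ blocks of $G$ satisfy $G_{21}=G_{12}^*$,
$G_{11}=\ii y(MM^*+y^2)^{-1}$ and $G_{22}=\ii y(M^*M+y^2)^{-1}$. Thus
$\im G$ is block diagonal, and each block has trace $nm(y)$. Also
\begin{equation}\label{eq:basic}
 r(y)\le2ny\,m(y),\qquad m(y)\le2m(2y),\qquad\norm{G(y)}_2^2=2n\,m(y)/y .
\end{equation}

\begin{lemma}\label{lem:meso}
For $M=A+X$ with any deterministic $A$, and $y\ge Cn^{-1/2}$, one has
$\E m(y)\le Cy^{-1/2}$.
\end{lemma}

\begin{proof}
Fix $t\ge Cn^{-1/2}$ and let
$F(M)=\max_{\norm U\le1}\bigl(\ip UM-\frac t2\norm U_2^2\bigr)$. The
maximizer is $U=\sum_j\min(1,s_j/t)u_jv_j^*$. Let $P_1$ and $P_2$ project
onto the spans of the $u_j$ and of the $v_j$ with $s_j\le t/2$. If
$V=P_1VP_2$ and $\norm V\le1/2$, then $\norm{U+V}\le1$ and
$\ip V{M-tU}=0$. Let $U'$ be the maximizer for $M'=M+\Delta$. Testing
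$F(M')$ with $U+V$, testing $F(M)$ with $U'$, and adding, we get
\begin{equation}\label{eq:bregman}
 \ip{U'-U}\Delta\ge\ip V\Delta-\tfrac t2\norm V_2^2 .
\end{equation}
Choose a constant $L_0$ such that each
$\tilde\xi_i=\one_{\{|\xi_i|\le L_0\}}(\xi_i-\E[\xi_i\mid|\xi_i|\le L_0])$
has covariance at least $\Id/2$. This vector is centered, and
$\E\tilde\xi_i\xi_i^{\mathsf T}=\E\tilde\xi_i\tilde\xi_i^{\mathsf T}$.
Obtain $M'$ by replacing $\xi_i$ with an independent copy $\xi_i'$, and take
$V=t^{-1}\sum_l\tilde\xi'_{il}P_1B_{il}P_2$. Then $\norm V\le1/2$ by the
lower bound on $t$. Exchangeability and \eqref{eq:bregman} give
\[
 \E\Bigl\langle U,\sum_l\xi_{il}B_{il}\Bigr\rangle
 =\frac12\E\ip{U'-U}\Delta\ge\frac1{8t}\E\sum_l\norm{P_1B_{il}P_2}_2^2 .
\]
Summing over $i$ and using \eqref{eq:flat}, we obtain
\[
 \frac{\E\,r(t/2)^2}{8Knt}\le\E\ip UX\le\sqrt n\,\E\norm X_2\le Cn.
\]
Hence $\E r(t)\le Cn\sqrt t$. Finally,
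$m(y)\le C(ny)^{-1}\sum_{j\ge0}4^{-j}r(2^jy)$.
\end{proof}

\section{Sparse coefficient sets and delocalization}

A rank-one matrix $uv^*$ can put much of its weight on about $n$ members of
a Bessel family only if $u$ or $v$ correlates with one of few small
subspaces. This replaces the compressible vectors of \cite{RV}. We then
show that the low singular vectors of $A+X$ avoid all these subspaces once
a small exceptional subspace has been removed.

\subsection{Rank-one matrices on sparse sets}

Put $\eps=1/100$ and $p=n^{9/10}$. Let $P_E$ denote the orthogonal
projection onto $E$. The next proof combines Maurey's sampling argument
\cite{Pisier} with a greedy decomposition of the Frieze--Kannan type
\cite{FK}.

\begin{lemma}[Sparse sets]\label{lem:sparse}
For every Bessel family $(D_\alpha)$ there is a collection $\mathcal E$ of
at most $e^p$ subspaces of $\C^n$, each of dimension at most $p$, with the
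following property. Put $|u|_*=\max_{E\in\mathcal E}|P_Eu|$. If
$|u|,|v|\le1$ and $\#I\le n^{1+\eps}$, then
\begin{equation}\label{eq:sparse}
 n\sum_{\alpha\in I}|u^*D_\alpha v|^2\le C\bigl(|u|_*+|v|_*+n^{-\eps}\bigr)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Indices with $\norm{D_\alpha}_2\le n^{-2}$ contribute at most $n^{-2+\eps}$
to the left side. Discard them, so that at most $Cn^5$ indices remain. By
duality it suffices to bound $|u^*Tv|$ for $T=\sum_{\alpha\in I}c_\alpha D_\alpha$
with real $c_\alpha$ and $\sum c_\alpha^2\le n$. Then $\norm T_2\le C$ and
$\sum|c_\alpha|\le\sigma:=n^{1+\eps}$.

Split the singular expansion of $D_\alpha$ as $D_\alpha^\flat+D_\alpha^\sharp$,
where $D_\alpha^\sharp$ contains the singular values above $n^{-3/4}$.
Since $\norm{D_\alpha}_2^2\le C/n$,
\[
 \norm{D_\alpha^\flat}\le n^{-3/4},\qquad
 \operatorname{rank}D_\alpha^\sharp\le Cn^{1/2},\qquad
 \norm{D_\alpha^\sharp}_1\le Cn^{-1/4}.
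\]
Split $T=T^\flat+T^\sharp$ accordingly. Let
$R_\alpha=(\ker D_\alpha^\sharp)^\perp$ and $b=\lceil n^{4/5}\rceil$.

Start with $E_0=\{0\}$. As long as $w=v-P_{E_0}v$ satisfies
$|P_{R_\alpha}w|>n^{-1/8}$ for some $\alpha$, add $R_\alpha$ to $E_0$. Each
step increases $|P_{E_0}v|^2$ by at least $n^{-1/4}$, so there are at most
$n^{1/4}$ steps. At the end $\dim E_0\le Cn^{3/4}$, and
$|P_{R_\alpha}w|\le n^{-1/8}$ for all $\alpha$.

The vector $T^\sharp w$ is a combination of left singular vectors of the
$D_\alpha^\sharp$, which form a fixed list of at most $Cn^6$ unit vectors.
By Cauchy--Schwarz, its coefficients have $\ell^1$ norm at most
\[
 \sum_\alpha|c_\alpha|\,\norm{D_\alpha}_2|P_{R_\alpha}w|\le Cn^{3/8+\eps}.
\]
Sampling $b$ terms in proportion to these coefficients gives root mean
square error at most $Cn^{3/8+\eps}b^{-1/2}$. Thus $T^\sharp w$ is within
$Cn^{-\eps}$ of the span $E_1$ of at most $b$ vectors from the list.

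The matrix $T^\flat$ is a convex combination of $0$ and the
$\pm\sigma D_\alpha^\flat$, which have norm at most $n^{1/4+\eps}$. By the
matrix Bernstein inequality, some average $\tilde T$ of $b$ of these
matrices satisfies $\norm{T^\flat-\tilde T}\le n^{-\eps}$. Also
\[
 s_{2b}(T^\flat)\le s_b(T)+s_b(T^\sharp)
 \le Cb^{-1/2}+C\sigma n^{-1/4}/b\le Cn^{-\eps}.
\]
Hence $T^\flat w$ is within $Cn^{-\eps}$ of the span $E_2$ of the first
$2b$ left singular vectors of $\tilde T$.

It follows that $Tw$ is within $Cn^{-\eps}$ of $E_1+E_2$. As $\norm T\le C$,
\[
 |u^*Tv|\le C|P_{E_0}v|+C|P_{E_1+E_2}u|+Cn^{-\eps}.
\]
Let $\mathcal E$ consist of all possible spaces $E_0$ and $E_1+E_2$. There
are at most $\exp(Cb\log n)\le e^p$ of them, each of dimension at most $3b$.
\end{proof}

\subsection{Truncation}\label{sec:trunc}

Until the end of Section~\ref{sec:micro} we work under the hypotheses of
Theorem~\ref{thm:small}, with $M=A+X$. Put
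\[
 \Lambda=n^{\delta/10^5},\qquad L=\Lambda^8,\qquad
 y_0=n^{-1/100},\qquad\lambda=\Lambda^\gamma,
\]
where the absolute constant $0<\gamma<1$ is chosen at the end. We write
$x\prec x'$ if $x\le\lambda^{C_0}x'$ for large $n$, with a numerical
constant $C_0$ that does not depend on $\gamma$. This notation absorbs
constants and powers of $\log n$.

Let $S=\{i:|\xi_i|>L\}$, and let $\mathcal F$ be generated by $S$ and
$(\xi_i)_{i\in S}$. We write $\alpha\in S$ if $\alpha=(i,l)$ with $i\in S$.
The covariance $\Sigma_i$ of $\xi_i$ conditioned on $|\xi_i|\le L$ lies
between $\Id/2$ and $2\Id$. For every $i$, replace the vector $(B_{il})_l$
by $\Sigma_i^{1/2}(B_{il})_l$. The new family is deterministic and
satisfies \eqref{eq:cov} with $2K$. From now on $B_\alpha$ denotes this
family, $D_\alpha$ its dual from Lemma~\ref{lem:dual}, and $|\cdot|_*$ the
seminorm that Lemma~\ref{lem:sparse} assigns to $(D_\alpha)$. Then
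\[
 M=A'+W,\qquad A'=A+\E[X\mid\mathcal F],\qquad
 W=\sum_{\alpha\notin S}\zeta_\alpha B_\alpha .
\]
Given $\mathcal F$, the vectors $\zeta_i$, $i\notin S$, are independent and
centered, with identity covariance and $|\zeta_i|\le3L$.

\begin{lemma}\label{lem:frozen}
With probability at least $1-C/\lambda$ the following hold.
\begin{enumerate}
\item[(i)] At least $n/4$ singular values of $A'$ are at most $\lambda$.
\item[(ii)] $\E[m(y_0)\mid\mathcal F]\le\lambda y_0^{-1/2}$.
\item[(iii)] $\norm{\sum_{\alpha\in S}B_\alpha B_\alpha^*}
 +\norm{\sum_{\alpha\in S}B_\alpha^*B_\alpha}\le CL^{-2}$.
\item[(iv)] For all $|u|,|v|\le1$ and all $I$ with $\#I\le n^{1+\eps}$,
\[
 n\sum_{\alpha\in I\cup S}|u^*D_\alpha v|^2\le C(|u|_*^2+|v|_*^2+L^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\E\norm{A'-A}_2^2\le Cn$ and
$s_{\lceil n/4\rceil}(A'-A)\le2\norm{A'-A}_2/\sqrt n$. Markov's and Weyl's
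inequalities give (i). Part (ii) follows from Lemma~\ref{lem:meso} and
Markov's inequality. The events $\{i\in S\}$ are independent, with
probabilities at most $dL^{-2}$. The summands in (iii) have norm at most
$C/n$, so (iii) follows from the matrix Chernoff inequality.

For (iv) consider
$\Xi(u,v)=\sum_{\alpha\in S}\min(|u^*D_\alpha v|^2,n^{-2-\eps})$. For fixed
$u,v$ this is a sum of independent terms bounded by $dn^{-2-\eps}$, with
mean at most $C/(nL^2)$. Chernoff's inequality gives $\Xi\le C/(nL^2)$
outside probability $\exp(-cn^{1+\eps}/L^2)$. The function $\sqrt\Xi$ is
$Cn^{-1/2}$-Lipschitz on the product of the unit balls. A $1/n$-net has
$\exp(Cn\log n)$ points, so the bound holds for all $u,v$ simultaneously.
At most $Cn^{1+\eps}$ indices satisfy $|u^*D_\alpha v|^2>n^{-2-\eps}$.
Apply \eqref{eq:sparse} to $I$ and to these indices, split into boundedly
many sets.
\end{proof}

We fix an outcome of $\mathcal F$ satisfying (i)--(iv). Until the last step
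of Section~\ref{sec:micro}, all probabilities are conditional on it. The
matrix Bernstein inequality gives
\begin{equation}\label{eq:norms}
 \Prob(\norm W>\lambda)\le2ne^{-c\lambda^2},\qquad
 \E\Bigl\|\sum_{\alpha\notin S}\zeta_\alpha D_\alpha\Bigr\|\le\lambda .
\end{equation}

\subsection{Low singular vectors}

Call a vector \emph{low} if it lies in the span of the $u_j$ with
$s_j\le y_0$, or in the span of the $v_j$ with $s_j\le y_0$.

\begin{proposition}[Delocalized component]\label{prop:deloc}
There are a deterministic orthogonal projection $\Pi\in\mathcal V$ and an
event $\Omega$ with $\Prob(\Omega^c)\le e^{-\lambda}$ on which
\begin{align}
 &|\Pi u|_*\le Cn^{-1/800}|u|&&\text{for every low }u,\label{eq:deloc}\\
 &|u|\le C\min(|Mu|,|M^*u|)+C\lambda|\Pi u|&&\text{for every }u\in\C^n.
 \label{eq:spread}
\end{align}
\end{proposition}

\begin{proof}
Write $G=G(y_0)$. By (ii), the matrix $\E(\im G_{11}+\im G_{22})$ has at
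most $2\lambda ny_0^{1/4}$ eigenvalues above $y_0^{-3/4}$. Choose
$\Pi\in\mathcal V$ whose kernel contains the corresponding eigenvectors and
has dimension at most $4\lambda n^{1-1/400}$.

Let $x\in\C^{2n}$ with $|x|\le1$. Changing $\zeta_i$ changes $\hat M$ by a
matrix $\Delta$ of norm at most $CLn^{-1/2}$, and the new resolvent is
$G'=G-G\Delta G+G\Delta G'\Delta G$. Therefore
\[
 |x^*(G'-G)x|^2\le CL^2\sum_l|x^*G\hat B_{il}Gx|^2
 +\frac{CL^4}{ny_0^4}\sum_l|\hat B_{il}Gx|^2 .
\]
The right side does not depend on the new value of $\zeta_i$. By
\eqref{eq:bessel}, its sum over $i$ is at most $v=CL^4y_0^{-6}/n$. If the
squared maximal one-coordinate changes of a function $Z$ of independent
variables always sum to at most $v$, then $\Prob(Z>\E Z+1)\le e^{-1/(2v)}$
\cite[Theorem~6.7]{BLM}. We apply this to $Z=\im x^*Gx$. Here
$1/v\ge n^{0.93}$.

Let $\mathcal N$ be a union of $1/2$-nets in the unit spheres of the spaces
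in $\mathcal E$. We may arrange that
\begin{equation}\label{eq:net}
 \#\mathcal N\le e^{Cp},\qquad|u|_*\le2\max_{x\in\mathcal N}|x^*u|.
\end{equation}
Outside probability $e^{-p}$ we then have
$(\Pi x)^*(\im G_{aa})\Pi x\le2y_0^{-3/4}$ for all $x\in\mathcal N$ and
$a=1,2$. The projections onto the two spaces of low vectors are bounded by
$2y_0\im G_{11}$ and $2y_0\im G_{22}$. Hence
$|x^*\Pi u|^2\le4y_0^{1/4}|u|^2$ for low $u$, which proves \eqref{eq:deloc}.

By (i) there is an orthogonal projection $P$ of rank at least $n/4$ with
$\norm{PA'}\le\lambda$. For a unit vector $x$, the function $|PMx|$ is
convex and $Cn^{-1/2}$-Lipschitz in $\zeta$. By \eqref{eq:flat} and (iii),
\[
 \E|PMx|^2\ge\sum_{\alpha\notin S}|PB_\alpha x|^2\ge c .
\]
Talagrand's inequality \cite{Talagrand} bounds the probability of a
deviation $t$ of $|PMx|$ from its median by $4\exp(-cnt^2/L^2)$. Thus
$|PMx|\ge c$ outside probability $4\exp(-cn/L^2)$. On
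$\{\norm W\le\lambda\}$ we have $\norm{PM}\le2\lambda$. A net of mesh
$c/\lambda$ in the unit sphere of $\ker\Pi$ has at most
$\exp(C\lambda n^{1-1/400}\log n)$ points. A union bound and
\eqref{eq:norms} give $|PMx|\ge c|x|$ for all $x\in\ker\Pi$, outside
probability $e^{-\lambda}/3$. Consequently
$c|u-\Pi u|\le|Mu|+2\lambda|\Pi u|$ for all $u$. The same argument applies
to $M^*$, and \eqref{eq:spread} follows.
\end{proof}

\section{Singular values at the microscopic scale}\label{sec:micro}

We integrate by parts against the compressed dual family $\Pi D_\alpha\Pi$.
This replaces the covariance of $X$ by that of $Y$. The resulting identity
bounds the density of singular values down to scale $1/n$. Integrated over
smaller scales, it bounds the least singular value.

\subsection{Integration by parts}

Fix a dyadic $\theta\in[1/n,1]$ and define
\[
 Q=\begin{pmatrix}Q_1&0\\0&Q_2\end{pmatrix}
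 =\Id+\sum_{\substack{\theta\le t\le1\\t\text{ dyadic}}}\im G(t),\qquad
 q=q_\theta=\frac1n\Tr Q_1=1+\sum_{\substack{\theta\le t\le1\\t\text{ dyadic}}}m(t).
\]
The matrix $Q$ is a function of $\hat M^2$ and is comparable to
$\Id+|G(\theta)|$ up to absolute constants. Hence for all $t>0$,
\begin{equation}\label{eq:factor}
 G(t)=Q^{1/2}U_tQ^{1/2},\qquad\norm{U_t}\le C\max(1,\theta/t).
\end{equation}
Fix $a,b\in\{1,2\}$ and put
\[
 k_i^2=\sum_l\norm{Q^{1/2}\hat B_{il}Q^{1/2}}_2^2,\qquad
 \tilde k_\alpha=\norm{Q_b^{1/2}\Pi D_\alpha\Pi Q_a^{1/2}}_2 .
\]
By \eqref{eq:bessel},
\begin{equation}\label{eq:total}
 \sum_ik_i^2+\sum_\alpha\tilde k_\alpha^2\le Cnq^2 .
\end{equation}

\begin{lemma}\label{lem:mass}
On $\Omega$, every $I$ with $\#I\le n^{1+\eps}$ satisfies
$\sum_{\alpha\in I\cup S}\tilde k_\alpha^2\le CL^{-2}nq^2$.
\end{lemma}

\begin{proof}
Let $(x_j)$ be the left singular basis of $M$ if $b=1$ and the right one if
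$b=2$. With auxiliary independent signs $\epsilon_j$, put
$u=(nq)^{-1/2}\sum_j\epsilon_jQ_b^{1/2}x_j$. Define $v$ from $Q_a$ in the
same way with new signs. These are unit vectors, and
$\tilde k_\alpha^2=(nq)^2\E_\epsilon|u^*\Pi D_\alpha\Pi v|^2$.

Write $u=u'+u''$, where $u'$ collects the terms with $s_j\le y_0$. Then
\eqref{eq:deloc} applies to $u'$. For $x\in\mathcal N$, the quantity
$x^*\Pi u''$ is a Rademacher sum whose squared coefficients add to at most
$C/(ny_0)$. By \eqref{eq:net} and the subgaussian maximal inequality,
\[
 \E_\epsilon|\Pi u|_*^2\le Cn^{-1/400}+Cp/(ny_0)\le CL^{-2}.
\]
The same holds for $v$. Apply Lemma~\ref{lem:frozen}(iv) to $\Pi u,\Pi v$
and average over the signs.
\end{proof}

Let $\phi:\R\to[0,1]$ be Lipschitz, equal to one on $(-\infty,1]$ and to
zero on $[2,\infty)$. Define the $2\times2$ matrices
\[
 g=\Bigl(\frac1n\Tr\Pi G_{a'b'}(\theta)\Bigr)_{a',b'},\qquad
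 \Theta=g\begin{pmatrix}0&\rho\\1&0\end{pmatrix}g .
\]
Note that $\norm g\le Cq$. Below, $\E_Y$ integrates a copy of $Y$
independent of $M$.

\begin{proposition}[Resolvent identity]\label{prop:ward}
Let $\theta\Lambda^{-3}\le y\le\theta$ and $G=G(y)$. Let $\chi$ be either
$\phi(q/\Lambda)$ or $\phi(q/\Lambda)\overline{\Theta_{ab}}/\Lambda^2$. Then
\begin{equation}\label{eq:ward}
 \Bigl|\E\,\chi\,\E_Y\Tr\bigl(\Pi Y\Pi\,(G\hat YG)_{ab}\bigr)\Bigr|
 \prec n\Lambda^{3/2}\theta/y .
\end{equation}
\end{proposition}

\begin{proof}
Put $R=\Lambda^3$, $\kappa=\Lambda^{-35}$ and
\[
 f_\alpha=\Tr(\Pi D_\alpha\Pi G_{ab}),\qquad
 \dot f_\alpha=-\Tr\bigl(\Pi D_\alpha\Pi(G\hat B_\alpha G)_{ab}\bigr).
\]
By Lemma~\ref{lem:dual} we must bound $\E\chi\sum_\alpha\dot f_\alpha$. We
compare it with $\E\chi\sum_{\alpha\notin S}\zeta_\alpha f_\alpha$. The
weight $\chi$ is bounded and vanishes for $q>2\Lambda$, and
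$\norm G_1\le Cnq\theta/y$. Hence \eqref{eq:norms} gives
\begin{equation}\label{eq:first}
 \Bigl|\E\chi\sum_{\alpha\notin S}\zeta_\alpha f_\alpha\Bigr|\prec n\Lambda\theta/y .
\end{equation}
For $\alpha=(i,l)\notin S$, let a prime denote replacement of $\zeta_i$ by
an independent copy $\zeta_i'$, and put $h=\zeta_i'-\zeta_i$. Then
\begin{equation}\label{eq:stein}
 \E\,\zeta_\alpha\chi f_\alpha=\E\,\zeta_\alpha'(\chi'f_\alpha'-\chi f_\alpha).
\end{equation}
Call $i$ \emph{regular} if $k_i\le\kappa$. This event does not depend on
$\zeta_i'$. We split the right side of \eqref{eq:stein} accordingly.

\emph{Perturbation bounds.} Let $i$ be regular. The matrix
$T=Q^{1/2}(\hat M'-\hat M)Q^{1/2}$ satisfies
$\norm T_2\le|h|k_i\le6L\kappa$. By \eqref{eq:factor}, for $t\ge y$,
\begin{equation}\label{eq:neumann}
 G'(t)=Q^{1/2}\sum_{j\ge0}(-U_tT)^jU_t\,Q^{1/2},\qquad\norm{U_tT}\le\tfrac12 .
\end{equation}
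Summing imaginary parts over dyadic $t\in[\theta,1]$ gives
\[
 \norm{Q^{-1/2}Q'Q^{-1/2}-\Id}\le C|h|k_i\log n\le\tfrac12 .
\]
Therefore
\begin{equation}\label{eq:compare}
 \tfrac12k_i\le k_i'\le\tfrac32k_i,\qquad\tfrac12q\le q'\le\tfrac32q,\qquad
 |q'-q|+\norm{g'-g}\prec|h|k_iq .
\end{equation}
It follows that $|\chi'-\chi|\prec|h|k_i\one_{\{q\le4\Lambda\}}$. By
\eqref{eq:neumann} at $t=y$, we have
$|f_\alpha'-f_\alpha|\le CR^2|h|k_i\tilde k_\alpha$. The terms of order at
least two in $T$ contribute at most $CR^3|h|^2k_i^2\tilde k_\alpha$ to this
difference.

\emph{Regular indices.} Write
\[
 \chi'f_\alpha'-\chi f_\alpha=\chi(f_\alpha'-f_\alpha)
 +(\chi'-\chi)(f_\alpha'-f_\alpha)+(\chi'-\chi)f_\alpha .
\]
The average of $\zeta_{il}'h_{l'}$ over $\zeta_i'$ is $\one_{\{l=l'\}}$. So
the linear part of the first term contributes $\chi\dot f_\alpha$ to
\eqref{eq:stein}. By \eqref{eq:total}, its remainder and the second term
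together contribute, after summation over $\alpha$,
\[
 \prec L^3R^3\kappa\,\E\one_{\{q\le4\Lambda\}}\sum_\alpha k_i\tilde k_\alpha
 \prec L^3R^3\kappa\,n\Lambda^2=n .
\]
The third term contributes
$\prec\E\one_{\{q\le4\Lambda\}}\sum_\alpha\one_{\{k_i\le\kappa\}}(1+|\zeta_i|)k_i|f_\alpha|$.
We estimate this by Cauchy--Schwarz. The Bessel bound, \eqref{eq:basic} and
$\theta\ge1/n$ give
\[
 \sum_\alpha|f_\alpha|^2\le\frac Cn\Bigl(\frac\theta y\Bigr)^2\norm{G(\theta)}_2^2
 \le Cnq\Bigl(\frac\theta y\Bigr)^2 .
\]
The primed quantities are independent of $\zeta_i$, so \eqref{eq:compare}
gives
\[
 \E\one_{\{q\le4\Lambda,\,k_i\le\kappa\}}(1+|\zeta_i|)^2k_i^2
 \le4\E\one_{\{q'\le6\Lambda\}}(1+|\zeta_i|)^2k_i'^2
 \le C\E\one_{\{q\le6\Lambda\}}k_i^2 .
\]
The sum of the right side over $i$ is at most $Cn\Lambda^2$. The third
term therefore contributes $\prec n\Lambda^{3/2}\theta/y$.

\emph{Irregular indices.} If $k_i>\kappa$, then $k_i'>\kappa/2$. This
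follows from \eqref{eq:compare} with $M$ and $M'$ interchanged. Let
$I=\{(i,l):k_i>\kappa/2\}$. Since $M$ and $M'$ have the same law, the
irregular indices contribute at most $6L\,\E|\chi|\sum_{\alpha\in I}|f_\alpha|$.
On $\{q\le2\Lambda\}$, the bound \eqref{eq:total} gives
$\#I\le Cn\Lambda^{72}\le n^{1+\eps}$.

Write $G_{ab}=\sum_j\beta_jx_j\tilde x_j^*$ with
$x_j,\tilde x_j\in\{u_j,v_j\}$ and $|\beta_j|\le(s_j^2+y^2)^{-1/2}$. Then
$\sum|\beta_j|\le CRnq$. On $\Omega$, apply \eqref{eq:sparse} and
\eqref{eq:deloc} to each term with $s_j\le y_0$. Apply the Bessel bound to
the sum of the other terms, whose Hilbert--Schmidt norm is at most
$\sqrt n/y_0$. This gives
\[
 \Bigl(\sum_{\alpha\in I}|f_\alpha|^2\Bigr)^{1/2}
 \le CRnq\cdot n^{-1/2-1/800}+C/y_0\le C\Lambda^4n^{1/2-1/800}.
\]
The irregular contribution on $\Omega$ is thus at most
$C\Lambda^{48}n^{1-1/800}\le n$.

\emph{Completion of the sum.} It remains to add $\chi\dot f_\alpha$ for the
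irregular indices and for those in $S$. We have
$|\dot f_\alpha|\le CR^2k_i\tilde k_\alpha$. On $\Omega$, Cauchy--Schwarz,
Lemma~\ref{lem:mass} and \eqref{eq:total} bound these terms by
$CR^2L^{-1}n\Lambda^2=Cn$. In the last two steps the sums are bounded by a
power of $n$ also on $\Omega^c$, so that event is negligible. Together with
\eqref{eq:first}, these estimates prove \eqref{eq:ward}.
\end{proof}

\subsection{The least singular value}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
First take $y=\theta$. We have
$(G\hat YG)_{ab}=G_{a1}YG_{2b}+G_{a2}Y^*G_{1b}$. By \eqref{eq:Y} and
\eqref{eq:basic},
\[
 \E_Y\Tr\bigl(\Pi Y\Pi(G\hat YG)_{ab}\bigr)
 =n\Theta_{ab}+O(\norm G_2^2/n)=n\Theta_{ab}+O(nq).
\]
The second weight in Proposition~\ref{prop:ward}, summed over $a,b$, yields
\begin{equation}\label{eq:theta}
 \E\,\phi(q/\Lambda)\norm\Theta_2^2\prec\Lambda^{7/2}.
\end{equation}
We claim that $\norm\Theta\ge|g_{11}g_{22}|$. If $\rho=0$, then
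$\Theta_{21}=g_{22}g_{11}$. If $\rho=1$, then
$\norm\Theta\ge|\det\Theta|^{1/2}=|\det g|$. This equals
$|g_{11}g_{22}|+|g_{12}|^2$, because $g_{11},g_{22}\in\ii[0,\infty)$ and
$g_{21}=\overline{g_{12}}$.

On $\Omega$, the bound \eqref{eq:spread} gives
$\Id\le CMM^*+C\lambda^2\Pi$, and likewise with $M^*M$. Taking traces
against $\im G_{aa}$ gives $m(\theta)\le C\theta+C\lambda^2|g_{aa}|$. So on
$\Omega$ the inequality $m(\theta)>\Lambda/(10\log n)$ forces
$\norm\Theta\ge\lambda^{-5}\Lambda^2$. By \eqref{eq:theta},
\begin{equation}\label{eq:onescale}
 \Prob\bigl(q_\theta\le\Lambda,\ m(\theta)>\Lambda/(10\log n)\bigr)\prec\Lambda^{-1/2}.
\end{equation}
There are at most $2\log n$ dyadic numbers in $[1/n,1]$. Suppose one of them
satisfies $m(\theta)>\Lambda/(10\log n)$, and take the largest. It is less
than one, and $m(\theta)\le2m(2\theta)$ shows that $q_\theta\le\Lambda$.
If there is none, then $q_\theta\le\Lambda$ at every scale. From now on let
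$\theta$ be the dyadic number in $[1/n,2/n)$. Summing \eqref{eq:onescale}
over the scales gives
\begin{equation}\label{eq:density}
 \Prob(q_\theta>\Lambda)\prec\Lambda^{-1/2}.
\end{equation}

Now put $\eta=\theta\Lambda^{-3}$, $\chi=\phi(q/\Lambda)$ and $Z=\Pi Y\Pi$.
The matrices $Z$ and $Y-Z$ are independent and centered, since they are
orthogonal components of a standard Gaussian vector of $\mathcal V$, up to
scaling. We may therefore replace $\hat Y$ by $\hat Z$ in \eqref{eq:ward}.
Take $(a,b)=(2,1)$ and note that
$\Tr(\hat ZG\hat ZG)=2\operatorname{Re}\Tr(Z(G\hat ZG)_{21})$.
Integration over $y\in[\eta,\theta]$ gives
\begin{equation}\label{eq:integrated}
 -\E\,\chi\int_\eta^\theta\E_Y\operatorname{Re}\Tr(\hat ZG(y)\hat ZG(y))\,dy
 \prec\Lambda^{3/2}.
\end{equation}
Let $e_j$, $1\le|j|\le n$, be the eigenvalues $\pm s_{|j|}$ of $\hat M$,
with eigenvectors $w_j=(u_{|j|},\pm v_{|j|})/\sqrt2$. Put
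$\sigma_{jk}=\E_Y|w_j^*\hat Zw_k|^2$ and
\[
 \psi(x)=\int_\eta^\theta\operatorname{Re}\frac{dy}{x-\ii y}
 =\arctan\frac x\eta-\arctan\frac x\theta .
\]
The left side of \eqref{eq:integrated} equals
$\E\chi\sum_{j,k}\sigma_{jk}\psi[e_j,e_k]$, where $\psi[\cdot,\cdot]$ is the
divided difference.

The function $\psi$ is odd and nonnegative on $[0,\infty)$, and
$\psi'(x)\ge-2\theta(|x|+\theta)^{-2}$. Treating equal and opposite signs
separately, we find
\[
 \psi[x,x']\ge-\frac{2\theta}{(|x|+\theta)(|x'|+\theta)}\quad\text{for all }x,x',
 \qquad\psi[x,x']\ge\frac1{4\eta}\quad\text{if }|x|,|x'|\le\eta .
\]
By \eqref{eq:flat}, the negative terms of the sum total at most
$C\theta\,\E_Y\norm{Q^{1/2}\hat ZQ^{1/2}}_2^2\le C\theta nq^2$ in absolute
value. This is at most $C\Lambda^2$ where $\chi\ne0$. If $s_n\le\eta$ and
$\Omega$ holds, then \eqref{eq:spread} gives
$|\Pi u_n|,|\Pi v_n|\ge c/\lambda$. The four terms with $j,k=\pm n$ then
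contribute at least
\[
 \frac1{2\eta}\E_Y|u_n^*Zv_n|^2\ge\frac c{\lambda^4n\eta}\ge c\lambda^{-4}\Lambda^3 .
\]
Hence \eqref{eq:integrated} implies
\begin{equation}\label{eq:least}
 \Prob(s_n\le\eta,\ q_\theta\le\Lambda)\prec\Lambda^{-1}.
\end{equation}

Choose $\gamma$ so small that the bounds \eqref{eq:density} and
\eqref{eq:least} are at most $1/\lambda$. Remove the conditioning by
Lemma~\ref{lem:frozen}. With probability at least $1-C/\lambda$ we have
$q_\theta\le\Lambda$ and $s_n>\eta$. On this event \eqref{eq:basic} gives
$r(t)\le4n\Lambda t$ for $t\ge\theta$. For $\eta\le t\le\theta$ it gives
$r(t)\le2n\theta\Lambda\le2n\Lambda^4t$, and $r(t)=0$ for $t<\eta$. Thus
$r(t)\le n^{1+\delta}t$ for all $t\ge0$. Taking $t=s_{n+1-j}$ proves the
theorem with $c_0=\gamma/10^5$.
\end{proof}

\section{Brown measures and finite-group convolutions}

Theorem~\ref{thm:small} removes the logarithmic singularity in Girko's
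Hermitization, which we use as in \cite{TV}. The regularized determinant is
then compared with its Gaussian and free counterparts.

\subsection{Logarithmic potentials}

\begin{proof}[Proof of Theorem~\ref{thm:brown}]
It suffices to prove convergence along an arbitrary sequence of models with
fixed $K,d,\omega$. Fix $z\in\C$; constants may now depend on $z$. Put
$M=A+X-z$ and
\[
 \ell_t(M)=\frac1{2n}\log\det(M^*M+t^2),\qquad\partial_t\ell_t(M)=m(t).
\]
Define $\ell_t(\mathsf x-z)$ and its derivative $m_{\rm free}(t)$ in the same
way with the trace $\tau_n$. We show that
\begin{equation}\label{eq:potential}
 \ell_0(M)-\ell_0(\mathsf x-z)\longrightarrow0\quad\text{in probability}.
\end{equation}

Since $s_{\lceil n/2\rceil}(A-z)\le\sqrt{2K}+|z|$, Theorem~\ref{thm:small}
gives $s_n(M)\ge n^{-2}$ with probability tending to one. On this event,
with $t_0=n^{-1/4}$, we have
$\ell_{t_0}(M)-\ell_0(M)\le C t_0m(t_0)\log n$. By Lemma~\ref{lem:meso},
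this bound has mean $o(1)$, and $\E(\ell_t(M)-\ell_{t_0}(M))\le C\sqrt t$.
Hence $\ell_t(M)-\ell_0(M)\to0$ in probability as first $n\to\infty$ and
then $t\to0$.

Let $\mathcal G$ be the image under $\mathrm{id}\otimes\tau$ of the
resolvent of the dilation of $\mathsf x-z$ at $\ii t$. It solves the matrix
Dyson equation \cite{HT}
\[
 \mathcal G^{-1}=\widehat{A-z}-\ii t-\sum_\alpha\hat B_\alpha\mathcal G\hat B_\alpha .
\]
The matrix $\im\mathcal G$ is positive and block diagonal, with both traces
equal to $nm_{\rm free}(t)$. By \eqref{eq:flat},
$-\im\mathcal G^{-1}\ge m_{\rm free}(t)/K$. Therefore
$m_{\rm free}\le\norm{\mathcal G}\le K/m_{\rm free}$, and
$0\le\ell_t(\mathsf x-z)-\ell_0(\mathsf x-z)\le\sqrt Kt$.

It remains to compare the potentials at a fixed $t>0$. Let $M^{\rm G}$ be
obtained by replacing the $\xi_i$ with standard Gaussian vectors. For a
self-adjoint Gaussian matrix $H$, put $\sigma^2=\norm{\E(H-\E H)^2}$, and let
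$v^2$ be the norm of the covariance matrix of its entries. By
\cite[Theorem~2.8]{BBvH}, its expected resolvent at $\ii y$ differs from
that of its free model by at most $\sigma^2v^2y^{-5}$ in norm. For the
dilation of $M^{\rm G}$ we have $\sigma^2v^2\le C/n$. Integration over
$y\ge t$ gives $|\E\ell_t(M^{\rm G})-\ell_t(\mathsf x-z)|\le C/(nt^4)$.
The Gaussian Poincar\'e inequality and the Bessel bound give
$\operatorname{Var}\ell_t(M^{\rm G})\le C/(nt)^2$.

Finally we use Lindeberg replacement, as in \cite[Theorem~5.2]{Zhao}. Since
$\ell_t=(2n)^{-1}\log|\det(\hat M-\ii t)|$, its derivatives of orders one,
two and three in a direction $\Delta$ are bounded by
$C_t\norm\Delta_2/\sqrt n$, $C_t\norm\Delta_2^2/n$ and
$C_t\norm\Delta_2^3/n$. Let $\varphi$ have three bounded derivatives, and
put $b_i^2=\sum_l\norm{B_{il}}_2^2$. Replacing $\xi_i$ by a Gaussian vector
changes $\E\varphi(\ell_t-\ell_t(\mathsf x-z))$ by at most
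\[
 C_{t,\varphi}\frac{b_i^2}n\Bigl(b_i+\E|\xi_i|^2\min(1,b_i|\xi_i|)\Bigr).
\]
We have $b_i\le Cn^{-1/2}$ and $\sum b_i^2\le Cn$. By uniform integrability
the total change tends to zero. This proves \eqref{eq:potential}.

Weyl's inequality and Brown's extension of it \cite{Brown} bound the second
moments of $\E\mu_{A+X}$ and $\nu_{\mathsf x}$ by a constant. By Jensen's
inequality, the two potentials in \eqref{eq:potential} are then bounded in
$L^2(dz\otimes d\Prob)$ over every bounded set of $z$. Their difference
therefore tends to zero in $L^1(dz\otimes d\Prob)$ over such sets. For
$f\in C_c^\infty(\C)$,
\[
 \int f\,d(\mu_{A+X}-\nu_{\mathsf x})=\frac1{2\pi}\int\nabla^2f(z)
 \bigl(\ell_0(A+X-z)-\ell_0(\mathsf x-z)\bigr)\,dz,
\]
where $\nabla^2$ is the Laplacian. The right side tends to zero in $L^1$.
The second moments give tightness, and the theorem follows.
\end{proof}

\subsection{Convolutions with general coefficients}

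We return to the series from which we started. Let $\Gamma$ be a finite
group with left regular representation $\mathsf L$, and put
$P_\xi=|\Gamma|^{-1/2}\sum_{g\in\Gamma}\xi_g\mathsf L_g$.

\begin{corollary}
Let the $\xi_g$ be independent copies of a fixed centered complex variable
with $\E|\xi|^2=1$. Let the $\xi_g^{\rm G}$ be independent centered Gaussians
with the same real covariance. As $|\Gamma|\to\infty$,
$d_{\rm BL}(\mu_{P_\xi},\mu_{P_{\xi^{\rm G}}})\to0$ in probability. Thus the
eigenvalue formula of \cite[Theorem~5.2]{Zhao} needs no Gaussian assumption.
\end{corollary}

\begin{proof}
After a rotation, $\beta=\E\xi^2\in[0,1]$. For an irreducible unitary
representation $\pi$ of degree $n_\pi$, let
$X_\pi=|\Gamma|^{-1/2}\sum_g\xi_g\pi(g)$. Then
$\mu_{P_\xi}=|\Gamma|^{-1}\sum_\pi n_\pi^2\mu_{X_\pi}$. In a suitable basis
$X_\pi$ has the covariance of $\sqrt\beta\,W+\sqrt{1-\beta}\,W'$. Here $W'$
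is complex Ginibre, and $W$ is an independent real, complex or quaternionic
Ginibre matrix according to the type of $\pi$ \cite[Section~5.2]{Zhao}. So
\eqref{eq:cov} holds with $K=4$. By Theorem~\ref{thm:brown}, the blocks with
$n_\pi>D$ contribute at most $2\sup_{n>D}\epsilon_n$ to the expected
distance.

Fix $D$ and a bounded continuous $f$. By Lindeberg's central limit theorem,
the laws of the pairs $(X_\pi,X_{\pi'})$ with degrees at most $D$ are
uniformly close to those of the Gaussian pairs. Hence
$|\Gamma|^{-1}\sum_{n_\pi\le D}n_\pi^2\int f\,d\mu_{X_\pi}$ has
asymptotically the same mean and variance as in the Gaussian case. There
the blocks are independent unless the representations are equal or
conjugate, so the variance is $O(D^2/|\Gamma|)$. Let $D\to\infty$. The
expected measures have second moments at most one, which gives tightness.
\end{proof}

\section*{Use of generative AI}

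The arguments and text of this paper were produced by an AI model.

\end{document}
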